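\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsfonts,amsmath}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tG}{\tilde G}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\diag}{\mathop{\mathrm{diag}}}

\begin{document}
\title{Bulk universality for deformed non-Hermitian random matrices with finite variance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H=A_0+H_0$, where $A_0$ is a deterministic $n\times n$ matrix and $H_0$ has iid centered complex entries whose law is not supported on a line. Assuming only that the entries have a finite variance, we prove that the rescaled eigenvalues near a bulk point converge to the Ginibre point process. No bound on the norm of $A_0$ is needed. If the norm grows at most polynomially, all correlation functions converge as well. For Gaussian $H_0$ we obtain pointwise asymptotics of all correlation functions, with a relative error of the optimal order which depends on $A_0$ through a single parameter.
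\end{abstract}

\section{Introduction}
We consider the $n\times n$ random matrices
\begin{equation}\label{H}
H=A_0+H_0,\qquad H_0=n^{-1/2}\{\xi_{ij}\}_{i,j=1}^n,
\end{equation}
where $A_0$ is a deterministic complex matrix and $\xi_{ij}$ are independent copies of a centered complex random variable $\xi$ with $\E|\xi|^2=1$. When $\xi$ is a standard complex Gaussian, (\ref{H}) is the deformed Ginibre ensemble.

On the global scale the spectrum of $H$ is understood in this generality. By the theorem of Tao, Vu and Krishnapur \cite{TVK}, under mild conditions on $A_0$ the eigenvalues $\lambda_1,\dots,\lambda_n$ have a limiting distribution, and it does not depend on the law of $\xi$. Its support is described in \cite{BC}.

The local counterpart is the \emph{bulk universality} conjecture. Define the correlation functions $p_k$ (in general, measures) by
\[
\E\sum_{j_1,\dots,j_k\ \mathrm{distinct}}f(\lambda_{j_1},\dots,\lambda_{j_k})=\int_{\C^k}f\,p_k\,d^2z_1\dots d^2z_k .
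\]
The conjecture says that near a bulk point, on the scale $n^{-1/2}$, they converge to the correlation functions of the \emph{Ginibre point process},
\begin{equation}\label{Gin}
p_k^{\rm Gin}(\zeta_1,\dots,\zeta_k)=\det\Big\{\pi^{-1}e^{-|\zeta_i|^2/2-|\zeta_j|^2/2+\zeta_i\bar\zeta_j}\Big\}_{i,j=1}^k .
\end{equation}

For $A_0=0$ this was proved by Tao and Vu \cite{TV15} when four moments of $\xi$ match the Gaussian ones. Maltsev and Osman \cite{MO} removed the matching condition for $\xi$ with all moments finite; real entries are treated in \cite{OsR,DY}. The weakest moment assumption we know of is due to Osman \cite{OsS}, whose theorem on sparse matrices covers $\xi$ with $4+\varepsilon$ moments. Ginibre limits for some other models were found recently in \cite{Han} (Gaussian block band matrices) and \cite{Vi} (ratios of random matrices at the origin, in a second moment setting). In the Hermitian case Aggarwal \cite{Ag} proved bulk universality under $2+\varepsilon$ moments, and Johansson \cite{Jo} under two moments for Gaussian divisible entries.

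For $A_0\ne0$, universality at the edge was established in \cite{CCEJ}, for bounded $A_0$ and $\xi$ with all moments. The bulk results known to us concern Gaussian $H_0$. The papers \cite{MO,OsS} give all correlation functions, even for a very small Gaussian part, provided that $A_0$ obeys multi-resolvent bounds of local law type. Zhang \cite{Zh} treats a class of normal $A_0$. Afanasiev, M.~Shcherbina and T.~Shcherbina \cite{AfSS} allow a general non-normal $A_0$ and prove the weak convergence of $p_2$.

In this paper we prove the conjecture for every $k$ and a general $A_0$, with no moment of $\xi$ beyond the second. To our knowledge this is new even for $A_0=0$.

Write $\av{M}=n^{-1}\Tr M$. For a square matrix $B$ and $s>0$ put
\begin{equation}\label{GK}
G_B(s)=(BB^*+s)^{-1},\qquad \tG_B(s)=(B^*B+s)^{-1},\qquad K_B(s)=B^*G_B(s)=\tG_B(s)B^* .
\end{equation}
Take a point $z_0\in\C$, which may depend on $n$, and let $A_z=A_0-z_0$. Suppose that the equation
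\begin{equation}\label{u}
\av{G_{A_z}(u_*^2)}=1
\end{equation}
has a solution $u_*>0$. This solution is unique, and $u_*\le1$. With the matrices (\ref{GK}) taken at $B=A_z$, $s=u_*^2$, define
\begin{equation}\label{rho}
\rho=u_*^2\av{G\tG}+\frac{|\av{KG}|^2}{\av{G^2}},\qquad\qquad \cN=nu_*^4\av{G\tG}.
\end{equation}
The parameter $\rho$ is the one of \cite{MO,AfSS}. The parameter $\cN$ measures how deep in the bulk $z_0$ lies.

\medskip
\textit{Assumptions (C1)--(C2):}
\begin{enumerate}
\item[(C1)] The law $\mu$ of $\xi$ does not depend on $n$, and $\E\xi=0$, $\E|\xi|^2=1$, $|\E\xi^2|<1$.
\item[(C2)] There is $c_*>0$ such that for all large $n$ equation (\ref{u}) is solvable and $\cN\ge c_*n$.
\end{enumerate}

\begin{theorem}\label{t:1}
Assume (C1)--(C2) and put $\zeta_j=\sqrt{\rho n}\,(\lambda_j-z_0)$. Then $\sum_j\delta_{\zeta_j}$ converges in distribution, in the vague topology, to the Ginibre point process. If in addition $\|A_z\|\le n^C$ for some $C$, then for every $k$ and every continuous compactly supported $f$ on $\C^k$
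\begin{equation}\label{t1}
\lim_{n\to\infty}\E\sum_{j_1,\dots,j_k\ \mathrm{distinct}}f(\zeta_{j_1},\dots,\zeta_{j_k})=\int_{\C^k}f\,p_k^{\rm Gin}.
\end{equation}
\end{theorem}

In the Gaussian case we prove a non-asymptotic statement, in which (C2) is not required.

\begin{theorem}\label{t:2}
Let $\xi$ be a standard complex Gaussian. For every $k$ and $R$ there is $C=C(k,R)$ with the following property. For all $n$, $A_0$, $z_0$ with $\cN\ge C$ and all $|\zeta_1|,\dots,|\zeta_k|\le R$,
\begin{equation}\label{t2}
\Big|(\rho n)^{-k}p_k\Big(z_0+\frac{\zeta_1}{\sqrt{\rho n}},\dots,z_0+\frac{\zeta_k}{\sqrt{\rho n}}\Big)-p_k^{\rm Gin}(\zeta)\Big|\le \frac{C}{\sqrt{\cN}}\;p_k^{\rm Gin}(\zeta).
\end{equation}
\end{theorem}

Condition (C2) is weaker than the assumptions of \cite{AfSS}. Those give $\av{A_zA_z^*}\le M$ and $u_*\ge c$, and also require limiting singular value distributions. The first bound implies that the spectral projections of $A_zA_z^*$ and $A_z^*A_z$ on $[0,4M]$ have rank at least $3n/4$. Hence $\av{G\tG}\ge\frac12(4M+1)^{-2}$, and (C2) follows. If $A_0$ is random and independent of $H_0$, both theorems apply conditionally on $A_0$.

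The statements are sharp in the following respects.
\begin{itemize}
\item The condition $|\E\xi^2|<1$ cannot be dropped. Without it $\xi$ takes values on a line, and for $A_0=0$, $z_0=0$ the points $\zeta_j$ are symmetric about this line.
\item For $A_0=0$ we have $\cN=n(1-|z_0|^2)^2$. So $\cN\to\infty$ exactly when the distance from $z_0$ to the edge is much larger than $n^{-1/2}$, which is the whole range of the limit (\ref{Gin}).
\item The order $\cN^{-1/2}$ in (\ref{t2}) cannot be improved, and (C2) cannot be replaced by $u_*\ge c$. Examples are given in the Appendix.
\end{itemize}
We do not treat real entries, and we do not obtain a rate of convergence for non-Gaussian $\xi$.

The proof of Theorem \ref{t:2} follows the scheme of Maltsev and Osman \cite{MO}: a partial Schur decomposition, a dual integral for the characteristic polynomials, and concentration on the sphere. Section \ref{s:2} contains the integral representation and Section \ref{s:3} its asymptotic analysis. What is added here is that every error term is bounded through $\cN$ by matrix inequalities, so that no other information on $A_0$ is needed.

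For Theorem \ref{t:1} we use the three-step strategy (see \cite{EY}) and the Lindeberg replacement in Girko's formula (see \cite{TV15,CES}). Three observations let us work with two moments and an arbitrary $A_0$. First, the local law of Section \ref{s:4} is uniform in the norm of the deformation, so the large entries of $H_0$ can be moved into $A_0$. (Large entries are separated by conditioning also in \cite{Ag}, and the use of a general deformation as a tool is advocated in \cite{CCEJ}.) Second, a Gaussian component can be compensated by changing $\mu$ on a compact set only. The two laws then behave as if their third moments matched, although these moments may not exist. Third, Harnack's inequality replaces the usual polynomial lower bound on the least singular value. Both theorems are proved in Section \ref{s:5}.

\medskip
\textit{Notation.} We denote by $\|\cdot\|$ and $\|\cdot\|_2$ the operator and Hilbert--Schmidt norms. For $s=\eta^2$ set
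\begin{equation}\label{cG}
\cG_B(\eta)=\begin{pmatrix}-i\eta&B\\B^*&-i\eta\end{pmatrix}^{-1}=\begin{pmatrix}i\eta G_B&K_B^*\\K_B&i\eta\tG_B\end{pmatrix},\qquad\|\cG_B(\eta)\|\le\eta^{-1}.
\end{equation}
The matrices $G$ and $\tG$ have the same spectrum, and
\begin{equation}\label{KK}
K^*K\le G\le s^{-1},\qquad KK^*\le\tG\le s^{-1},\qquad \tG K=KG .
\end{equation}
If they are computed for $B-z$, then with $\partial=\partial/\partial z$
\begin{equation}\label{der}
\partial\log\det G^{-1}=-\Tr K,\quad \partial K=K^2,\quad\bar\partial K=-s\tG G,\quad\partial\tG=K\tG,\quad\bar\partial\tG=\tG K^* .
\end{equation}

\section{Integral representation}\label{s:2}
In this section $\Gamma$ denotes a square matrix, of the appropriate size, with iid standard complex Gaussian entries. We express the correlation functions of $B+\Gamma$ through the function
\begin{equation}\label{D}
D_M(S,Z,Z')=e^{-\Tr S}\det\big(S\otimes I+(I\otimes M-Z\otimes I)(I\otimes M^*-Z'\otimes I)\big),
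\end{equation}
where $M$ is a square matrix and $S,Z,Z'$ are $m\times m$ matrices.

On the unit sphere of a $d$-dimensional complex space let $\omega$ be the surface measure divided by $2\pi^d$, that is, $\omega(dv)=\pi^{-d}\delta(|v|^2-1)dv$. For Hermitian $S$ put $dS=\prod_i dS_{ii}\prod_{i<j}d^2S_{ij}$. Let $dU$ be the Haar probability measure on $U(k)$, and let $V(z)=\prod_{i<j}(z_i-z_j)$.

\begin{proposition}\label{p:repr}
Let $B$ be an $n\times n$ matrix, $k<n$ and $Z=\diag\{z_1,\dots,z_k\}$. The $k$th correlation function of $B+\Gamma$ at $z_1,\dots,z_k$ equals
\begin{equation}\label{repr}
\pi^{-k}|V(z)|^2\int\omega(dv_1)\dots\int\omega(dv_k)\,F(B_k)\prod_{j=1}^ke^{-|(B_{j-1}-z_j)v_j|^2}.
\end{equation}
Here $v_j$ runs over the unit sphere of $\{v_1,\dots,v_{j-1}\}^\perp$, $B_0=B$, $B_j$ is the compression of $B$ to $\{v_1,\dots,v_j\}^\perp$, and
\begin{equation}\label{F}
F(M)=\frac{\pi^{-k(k-1)/2}}{\prod_{j<k}j!}\int_{S>0}dS\int_{U(k)} dU\,D_M(S,Z,Z'),\qquad Z'=S^{-1/2}UZ^*U^*S^{1/2}.
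\end{equation}
The integrand in (\ref{F}) satisfies
\begin{equation}\label{Fisch}
|D_M(S,Z,Z')|^2\le D_M(S,Z,Z^*)\,D_{M^*}(U^*SU,Z^*,Z).
\end{equation}
\end{proposition}

\begin{proof}
We use the partial Schur formula \cite[Corollary 4.2]{MO}. Complete $v_1,\dots,v_k$ to an orthonormal basis. Consider the matrices whose first $k$ columns in this basis are upper triangular with diagonal $z_1,\dots,z_k$, and let $H^{(k)}$ be the lower right block of size $n-k$. The formula states that for a random matrix with a density $P$ the $k$th correlation function is $(2\pi)^{-k}|V(z)|^2$ times the integral of $P\prod_j|\det(H^{(k)}-z_j)|^2$. The integration is over the free entries and over the $v_j$ with the surface measures.

For $P(H)=\pi^{-n^2}e^{-\|H-B\|_2^2}$ the free entries of the first $k$ rows integrate to one. The entries of the $j$th column on and below the diagonal give $\pi^{-(n-j+1)}e^{-|(B_{j-1}-z_j)v_j|^2}$. We get (\ref{repr}) with $F(M)=\E\prod_j|\det(M+\Gamma-z_j)|^2$.

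Put $\cM=I\otimes M-Z\otimes I$ and $\mathcal H=\cM+I\otimes\Gamma$. The product of determinants is the Berezin integral of $\exp\{\bar\psi\mathcal H\phi-\bar\phi\mathcal H^*\psi\}$ over Grassmann vectors $\psi_j,\bar\psi_j,\phi_j,\bar\phi_j$, $j\le k$. Averaging over $\Gamma$ produces the factor
\[
\exp\sum_{j,l}(\bar\psi_j\psi_l)(\bar\phi_l\phi_j)=\E_Q\exp\Big\{-\sum_{j,l}\big(Q_{jl}\bar\psi_j\psi_l+\bar Q_{jl}\bar\phi_l\phi_j\big)\Big\},
\]
where $Q$ is a $k\times k$ matrix of iid standard complex Gaussians. This gives the known duality (cf.\ \cite{MO})
\[
F(M)=\E_Q\det\mathbf M,\qquad\mathbf M=\begin{pmatrix}Q\otimes I&-\cM\\ \cM^*&Q^*\otimes I\end{pmatrix}.
\]
Write $Q=S^{1/2}U$. Then $U$ is Haar distributed and independent of $S$, and the density of $S$ is $e^{-\Tr S}$ times the constant in (\ref{F}). By the Schur complement formula $e^{-\Tr S}\det\mathbf M=D_M(S,Z,(Q^*)^{-1}Z^*Q^*)$, which proves (\ref{F}). Finally, $\det\mathbf M\mathbf M^*$ does not exceed the product of the determinants of its two diagonal blocks (Fischer's inequality). This is (\ref{Fisch}).
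\end{proof}

\section{Saddle-point analysis}\label{s:3}
We now find the asymptotics of the three ingredients of (\ref{repr}). Throughout the section $B=\sqrt nA_z$, and the matrices (\ref{GK}) are taken at $s=nu_*^2$, so that $\Tr G_B=1$. Put
\[
\alpha=\Tr G_B\tG_B,\quad\beta=\Tr K_BG_B,\quad\gamma=\Tr G_B^2,\quad b=\beta/\sqrt\gamma,\quad\epsilon=\cN^{-1/2},\quad r=\rho^{-1/2}.
\]
Then $\rho=s\alpha+|b|^2$, $\cN=s^2\alpha\le n$ and $\alpha\le\gamma$. Hence
\begin{equation}\label{scales}
\frac1{s\sqrt\gamma}\le\frac1{s\sqrt\alpha}=\epsilon,\qquad r\le\frac1{\sqrt{s\alpha}}=\epsilon\sqrt s,\qquad r^2\sqrt\alpha\le\epsilon,\qquad r|b|\le1 .
\end{equation}
All constants in this section depend only on $k$ and $R$, and $\epsilon$ is assumed to be small in terms of $k$ and $R$.

Call $M$ \emph{admissible} if it is a compression of $B$ to a subspace of codimension at most $k$. For such $M$ define
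\[
h_M(z)=\log\det(MM^*+s)-s+\log|\det(1-zK_M)|^2+\Re(b^2z^2).
\]
This quantity may be large, but it cancels in (\ref{repr}).

\begin{proposition}\label{p:saddle}
Let $M$ be admissible, $|z|,|z'|\le Rr$, and $z_j=r\zeta_j$ with distinct $\zeta_j$, $|\zeta_j|\le R$. Then
\begin{align}
F(M)&=(2\pi)^{k/2}\gamma^{-k^2/2}e^{\sum_jh_M(z_j)}\,\frac{\det\{e^{\zeta_i\bar\zeta_j}\}}{|V(\zeta)|^2}\,(1+O(\epsilon)),\label{asF}\\
I_M(z):=\int e^{-|(M-z)v|^2}\omega(dv)&=(2\pi\gamma)^{-1/2}e^{-h_M(z)-\rho|z|^2}(1+O(\epsilon)).\label{asI}
\end{align}
Let $v$ have the law $I_M(z)^{-1}e^{-|(M-z)v|^2}\omega(dv)$, and let $M_v$ be the compression of $M$ to $v^\perp$. If the codimension of $M$ is less than $k$, then
\begin{equation}\label{ash}
\big\|(\gamma\rho)^{-1}e^{h_{M_v}(z')-h_M(z')}-1\big\|_{L^k}=O(\epsilon).
\end{equation}
\end{proposition}

We begin with two remarks. By the Schur complement formula, $\cG_M(\sqrt s)$, extended by zero, differs from $\cG_B(\sqrt s)$ by a matrix of rank at most $2k$. Both have norm at most $s^{-1/2}$. Therefore
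\begin{equation}\label{stab}
\begin{aligned}
\Tr G_M&=1+O(s^{-1}),&\Tr K_MG_M&=\beta+O(s^{-3/2}),\\
\Tr G_M^2&=\gamma+O(s^{-2})=\gamma(1+O(\epsilon^2)),\quad&\Tr G_M\tG_M&=\alpha+O(s^{-2})=\alpha(1+O(\epsilon^2)).
\end{aligned}
\end{equation}
Next, for $|z|\le Rr\le R\epsilon\sqrt s$ we have $|(M-z)v|^2+s|v|^2=(1+O(\epsilon))(|Mv|^2+s|v|^2)$, and likewise for $M^*$. Thus, in the sense of quadratic forms,
\begin{equation}\label{forms}
G_{M-z}=(1+O(\epsilon))G_M,\qquad\tG_{M-z}=(1+O(\epsilon))\tG_M .
\end{equation}

All three formulas of the proposition come from one expansion, which is proved at the end of the section.

\begin{lemma}\label{l:exp}
Let $M$ be admissible and $m\le k$. Let $Z=\diag\{z_1,\dots,z_m\}$, let $Z'$ be similar to $Z^*$, and let $\|Z\|,\|Z'\|\le2Rr$. Then for every complex $m\times m$ matrix $Y$ with $y:=1+\|Y\|\le2\epsilon^{-1/3}$
\[
D_M(s+\gamma^{-1/2}Y,Z,Z')=\exp\Big\{\sum_{j}h_M(z_j)-\frac12\Tr(Y-bZ-\bar bZ')^2+\rho\Tr ZZ'+O(\epsilon y^3)\Big\}.
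\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:saddle}]
\emph{Formula (\ref{asF}).} Substitute $S=s+\gamma^{-1/2}Y$ in (\ref{F}). The function
\[
\varphi(Y)=\log D_M(S,Z,Z^*)-\sum_j h_M(z_j)
\]
is concave on the convex set $\{S>0\}$, since $\log\det$ is concave. By Lemma \ref{l:exp} there is a constant $C_1$ such that $\varphi=O(1)$ for $\|Y\|\le C_1$ and $\varphi(Y)\le\varphi(0)-1$ for $\|Y\|=C_1$. Hence $\varphi(Y)\le C-\|Y\|/C_1$ on the whole set.

Replacing $B$ by $B^*$ preserves $s,\alpha,\gamma$ and conjugates $b$, and the function $h_{M^*}(\bar z)$ built from $B^*$ equals $h_M(z)$. So the same bound holds for the second factor in (\ref{Fisch}), and
\[
|D_M(S,Z,Z')|\le Ce^{\sum_jh_M(z_j)}e^{-c\|Y\|}.
\]
This allows us to discard the region $\|Y\|>\epsilon^{-1/3}$.

In the remaining region $S=s(1+O(\epsilon y))$, so $Z'=UZ^*U^*+O(\epsilon yr)$. We apply Lemma \ref{l:exp} and replace $Z'$ by $UZ^*U^*$ in the exponent, at the cost of $O(\epsilon y^2)$. The integral of $e^{-\Tr(Y-Y_0)^2/2}$ over Hermitian $Y$ equals $(2\pi)^{k/2}\pi^{k(k-1)/2}$ for every complex $Y_0$. Therefore
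\[
F(M)=\frac{(2\pi)^{k/2}\gamma^{-k^2/2}}{\prod_{j<k}j!}\,e^{\sum_jh_M(z_j)}\Big(\int e^{\rho\Tr ZUZ^*U^*}dU+O(\epsilon)\Big).
\]
By the Harish-Chandra--Itzykson--Zuber formula \cite{IZ}, the last integral equals $\prod_{j<k}j!\cdot\det\{e^{\zeta_i\bar\zeta_j}\}/|V(\zeta)|^2$. Expanding the exponentials and using the Cauchy--Binet formula, we see that it is at least $1$. This gives (\ref{asF}).

\smallskip
\emph{Formula (\ref{asI}).} Put $\Sigma=\tG_{M-z}$. For a positive matrix $\Sigma'$ let $q(\Sigma')$ be the density at the point $1$ of $|v|^2$, where $v$ is a complex Gaussian vector with covariance $\Sigma'$. Then $q(\Sigma)=D_M(s,z,\bar z)I_M(z)$. By Fourier inversion
\begin{equation}\label{Four}
q(\Sigma')=\frac1{2\pi\sqrt\gamma}\int_{\mathbb R}\frac{e^{ix/\sqrt\gamma}\,dx}{\det(1+ix\gamma^{-1/2}\Sigma')},\qquad
I_M(z)=\frac1{2\pi\sqrt\gamma}\int_{\mathbb R}\frac{dx}{D_M(s+ix\gamma^{-1/2},z,\bar z)} .
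\end{equation}
The eigenvalues $\theta_i$ of $20\,\tG_M^2/\gamma$ satisfy $\theta_i\le20\epsilon^2\le1$ and $\sum\theta_i\ge10$. Since $1+\theta a\ge(1+a)^\theta$ for $0\le\theta\le1$, $a\ge 0$, every $\Sigma'\ge\tG_M/2$ obeys
\begin{equation}\label{tail}
|\det(1+ix\gamma^{-1/2}\Sigma')|^2\ge\prod_i(1+\theta_ix^2/80)\ge(1+x^2/80)^{10}.
\end{equation}
By Lemma \ref{l:exp}, $D_M(s,z,\bar z)=e^{h_M(z)+O(1)}$. So (\ref{tail}) lets us discard $|x|>\epsilon^{-1/3}$ in the second integral of (\ref{Four}). For the other $x$ the lemma shows that the integrand is
\[
\exp\big\{-h_M(z)-\rho|z|^2+\tfrac12(ix-2\Re (bz))^2\big\}\big(1+O(\epsilon(1+|x|)^3)\big),
\]
and (\ref{asI}) follows. We have also shown that
\begin{equation}\label{q}
q(\Sigma)\ge c\gamma^{-1/2},\qquad q(\Sigma')\le C\gamma^{-1/2}\quad\text{for }\Sigma'\ge\tG_M/2 .
\end{equation}

\smallskip
\emph{Formula (\ref{ash}).} Let $T$ be Hermitian, and suppose that $T_1=\Sigma^{1/2}T\Sigma^{1/2}$ satisfies $\|T_1\|_2\le1/2$. Then $(\Sigma^{-1}-T)^{-1}\ge\frac23\Sigma$, and (\ref{q}) gives
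\[
\E e^{v^*Tv}=\frac{q((\Sigma^{-1}-T)^{-1})}{q(\Sigma)\det(1-T_1)}\le Ce^{\Tr T\Sigma}.
\]
Apply this to multiples of the Hermitian and anti-Hermitian parts of an arbitrary matrix $T$. We obtain
\begin{equation}\label{conc}
\|v^*Tv-\Tr T\Sigma\|_{L^{2k}}\le C\|\Sigma^{1/2}T\Sigma^{1/2}\|_2 .
\end{equation}
Lemma \ref{l:exp} with $m=1$, $Y=0$, and Jacobi's formula for the minors of (\ref{cG}) yield
\begin{align}
(1+O(\epsilon))\,e^{h_{M_v}(z')-h_M(z')}&=\frac{D_{M_v}(s,z',\bar z')}{D_M(s,z',\bar z')}\notag\\
&=s\,(v^*G_{M-z'}v)(v^*\tG_{M-z'}v)+|v^*K_{M-z'}v|^2 .\label{Jac}
\end{align}
For positive $T_1$ we have $\|T_1\|_2^2\le\|T_1\|\Tr T_1$. So for $T=G_{M-z'}$ and $T=\tG_{M-z'}$ the right side of (\ref{conc}) is $O(\sqrt\alpha/s)$ and $O(\sqrt\gamma/s)$ respectively. By (\ref{scales})--(\ref{forms}), the first two forms in (\ref{Jac}) are thus $\alpha(1+O(\epsilon))$ and $\gamma(1+O(\epsilon))$ in $L^{2k}$.

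For $T=K_{M-z'}$ the right side of (\ref{conc}) is $O(\sqrt{\gamma/s})$. To find the mean, note that by (\ref{KK}) and (\ref{forms}), at every point of the disc of radius $Rr$,
\[
\|K^2\|_2^2,\quad s^2\|\tG G\|_2^2,\quad \Tr K\tG K^*\quad\text{are at most}\quad\Tr G\tG=O(\alpha).
\]
By (\ref{der}), the derivatives of $K_{M-z}$ are then $O(\sqrt\alpha)$ in the norm $\|\cdot\|_2$, and those of $\Tr K_{M-z}\tG_{M-z}$ are $O(\sqrt{\alpha\gamma})$. Moving first $z'$ to $z$ and then $z$ to $0$, we get
\[
\Tr K_{M-z'}\Sigma=\Tr K_MG_M+O(r\sqrt{\alpha\gamma})=\beta+O(\sqrt{\gamma/s}).
\]
Since $\sqrt{\gamma/s}\le\epsilon\sqrt{\gamma\rho}$ and $s\alpha\gamma+|\beta|^2=\gamma\rho$, the right side of (\ref{Jac}) is $\gamma\rho(1+O(\epsilon))$ in $L^k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:exp}]
We omit the index $M$. Put $L=G^{1/2}M^*G^{1/2}$ and $J=sG^{1/2}\tG G^{1/2}$. Then $\|L\|\le s^{-1/2}$, $L$ is similar to $K$, and $LL^*=G-J$. After multiplication by $I\otimes G^{1/2}$ on both sides, the matrix in (\ref{D}) becomes
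\[
(1-Z\otimes L)(1-Z'\otimes L^*)+\gamma^{-1/2}Y\otimes G+ZZ'\otimes J .
\]
(A factorization of this kind is used in \cite[Section 3]{AfSS}.) Since $Z'$ is similar to $Z^*$, it follows that
\begin{align}
D_M&=\exp\Big\{\sum_j\big(h_M(z_j)-\Re(b^2z_j^2)\big)-\gamma^{-1/2}\Tr Y\Big\}\det(1+\cE),\label{fact}\\
\cE&=(1-Z\otimes L)^{-1}\big(\gamma^{-1/2}Y\otimes G+ZZ'\otimes J\big)(1-Z'\otimes L^*)^{-1}.\notag
\end{align}
By (\ref{scales}) and (\ref{stab}), $r\|L\|\le\epsilon$, $r^2\Tr J=O(1)$ and $r^2\|J\|_2=O(\epsilon)$; for the last bound we used $0\le J\le s^{-1}$. Hence $\|\cE-\gamma^{-1/2}Y\otimes G\|_2=O(\epsilon y)$, $\|\cE\|=O(\epsilon y)$ and $\|\cE\|_2=O(y)$. This gives
\begin{equation}\label{logdet}
\log\det(1+\cE)=\Tr\cE-\tfrac12\Tr\cE^2+O(\|\cE\|\,\|\cE\|_2^2)=\Tr\cE-\tfrac12\Tr Y^2+O(\epsilon y^3).
\end{equation}
The term with $J$ contributes $s\alpha\Tr ZZ'+O(\epsilon)$ to $\Tr\cE$. The term with $Y$ contributes
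\[
\gamma^{-1/2}\sum_{p,q\ge0}\Tr(Z^pYZ'^q)\,\Tr(L^pGL^{*q}).
\]
By (\ref{stab}), the summands with $p+q\le1$ give $\gamma^{-1/2}\Tr Y+\Tr Y(bZ+\bar bZ')+O(\epsilon y)$. For the other summands we use
\[
\Tr LGL^*=\Tr GKK^*\le\Tr G\tG,\qquad L^2=G^{1/2}\tG^{1/2}(M^*G^{1/2})^2,\qquad\|M^*G^{1/2}\|\le1 .
\]
In particular $\|L^2\|_2^2\le\Tr G\tG$. Thus $|\Tr L^pGL^{*q}|\le C\sqrt{\alpha\gamma}\,s^{-(p+q-2)/2}$ whenever $p+q\ge2$, and these summands give $O(yr^2\sqrt\alpha)=O(\epsilon y)$ in total. It remains to insert the result in (\ref{logdet}) and (\ref{fact}), and to complete the square using $\rho=s\alpha+|b|^2$.
\end{proof}

\section{Resolvent estimates}\label{s:4}
In this section we assume (C1)--(C2) and collect the bounds needed to compare $H$ with a Gaussian divisible matrix. This matrix is provided by the next lemma, which is proved in the Appendix.

\begin{lemma}\label{l:match}
There is a compactly supported finite signed measure $\nu$ such that for all small $t>0$ the measure $\mu_t=\mu-t\nu$ is a centered probability measure of variance $1-t$, and $\mu_t\ge\mu/2$. Let $\xi'$ have the law $\mu_t$, let $\chi$ be an independent standard complex Gaussian, and put $\tilde\xi=\xi'+\sqrt t\chi$. If $\varphi\in C^4(\C)$ satisfies $|\nabla^j\varphi(x)|\le n^{-j/2}(1+|x|/n)$ for $0\le j\le4$, then
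\[
|\E\varphi(\tilde\xi)-\E\varphi(\xi)|\le Ctn^{-2},
\]
where $C$ depends only on $\mu$.
\end{lemma}

From now on
\[
\tau=10^{-4},\qquad\vartheta=\tau/10,\qquad t=n^{-\tau},\qquad\eta_0=n^{-1-\vartheta}.
\]
Let $H'$ and $\tilde H$ be the matrices (\ref{H}) built from $\xi'$ and $\tilde\xi$. By a \emph{hybrid} we mean a matrix $\hat H=A_0+n^{-1/2}\{x_{ij}\}$ with independent $x_{ij}$, each distributed as $\xi$, $\xi'$ or $\tilde\xi$, except possibly one entry, which may be an arbitrary constant.

An event has \emph{overwhelming probability} if it fails with probability $O(n^{-D})$ for every $D$. We write $X\prec Y$ if $|X|\le n^aY$ with overwhelming probability for every $a>0$. All $o(1)$ terms are bounded by deterministic sequences.

\begin{proposition}\label{p:res}
There is $c_1>0$ such that the following holds.

(i) Uniformly in hybrids $\hat H$, $|z-z_0|\le c_1$ and $0<\eta\le1$,
\[
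\max_{a,b}|\cG_{\hat H-z}(\eta)_{ab}|\prec1+(n\eta)^{-1}.
\]

(ii) With overwhelming probability, equation (\ref{u}) with $t^{-1/2}(H'-z_0)$ in place of $A_z$ is solvable, and the corresponding parameters (\ref{rho}) satisfy $\cN'\ge cnt^2$ and $\rho'=t\rho\,(1+o(1))$.

(iii) Let $\hat H$ be $H$ or $\tilde H$, and put $\cT(z)=\eta_0^2\,\Tr G_{\hat H-z}(\eta_0^2)$. For every $p\ge1$ we have $\E\,\cT(z)^p=O(n^{-\vartheta/3})$, uniformly in $|z-z_0|\le c_1$.
\end{proposition}

The proposition rests on a weak isotropic local law in which the norm of the deformation plays no role. Its proof follows that of the proposition.

\begin{lemma}\label{l:loc}
Fix $0<\delta\le1/100$ and $0<c_0\le1$. Let $\sigma^2\in[1/2,2]$, and let $A$ be a deterministic matrix with $\sigma^2\av{G_A(c_0^2)}\ge1$. Let $X$ have independent centered entries with $|X_{ij}|\le2n^{\delta-1/2}$ and $\sigma_{ij}^2:=n\E|X_{ij}|^2\le2$. Suppose that the sum of $(\sigma^2_{ij}-\sigma^2)^2$ over each row and each column is at most $n^{1-\delta}$. For $0\le\eta\le1$ let $w=w(\eta)\in[c_0,2]$ be the solution of
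\begin{equation}\label{w}
\Phi(w):=\eta/w+\sigma^2\av{G_A(w^2)}=1 .
\end{equation}
Then, uniformly in $A$, $\sigma$, the law of $X$, deterministic unit vectors $x,y$ and $\eta\in[n^{-1+4\delta},1]$,
\[
x^*\big(\cG_{A+X}(\eta)-\cG_A(w)\big)y\prec n^{-\delta/8}.
\]
\end{lemma}

The solution exists and is unique, because $\Phi$ decreases and $\Phi(c_0)\ge1\ge\Phi(2)$. By Jensen's inequality
\begin{equation}\label{Phi'}
-\Phi'(u)=\eta/u^2+2\sigma^2u\av{G_A(u^2)^2}\ge c\,\Phi(u)^2,\qquad u\ge c_0/2 .
\end{equation}
We write $\cG_{xy}=x^*\cG y$, with an index $a$ standing for the basis vector $e_a$. We will use the Ward identity $\|\cG y\|^2=\|\cG^*y\|^2=\Im\cG_{yy}/\eta$. Together with the monotonicity of $\eta\Im\cG_{yy}(\eta)$, it bounds $\partial_\eta\cG_{xy}$. Integrating this bound we get, for $\eta\le\eta_1$,
\begin{equation}\label{mono}
|\cG_{xy}(\eta)|\le|\cG_{xy}(\eta_1)|+\frac{\eta_1}{\eta}\,|\cG_{xx}(\eta_1)\cG_{yy}(\eta_1)|^{1/2}.
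\end{equation}

\begin{proof}[Proof of Proposition \ref{p:res}]
\emph{Reduction to Lemma \ref{l:loc}.} Let either $\delta\le\tau$, or $\hat H=H'$ and $\delta=1/100$. Call an entry large if its variable $\xi$ or $\xi'$ exceeds $n^\delta$ in modulus. Let $\mathcal F$ be generated by the positions and the values of these large variables and by all the Gaussians $\chi$. Put $A'=\E(\hat H|\mathcal F)$ and $X=\hat H-A'$.

Given $\mathcal F$, the entries of $X$ are independent, centered and bounded by $2n^{\delta-1/2}$. Let $\sigma^2=1+o(1)$ be the variance of $\xi'$ conditioned on $|\xi'|\le n^\delta$. The same quantity for $\xi$ is $\sigma^2+O(t)$, since $\nu$ has compact support. An entry is large with probability at most $n^{-2\delta}$. So with overwhelming probability every row and column contains at most $2n^{1-2\delta}$ large entries, and the variance condition of Lemma \ref{l:loc} holds in both cases.

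Apart from the exceptional entry, $A'-A_0$ has independent entries whose second moments are at most $\theta_n^2/n$, where
\[
\theta_n^2=C\big(t+\E|\xi|^2\mathbf 1_{|\xi|>n^\delta}\big)\to0 .
\]
By the inequalities of Markov and Hoeffding, with overwhelming probability at most $\theta_nn+n^{2/3}$ rows of $A'-A_0$ have squared norm above $\theta_n$. Then $A'-A_0=E_1+E_2$ with $\mathrm{rank}\,E_1=o(n)$ and $\|E_2\|_2^2=o(n)$. Put $c_0^2=c_*/2$. The resolvent identity gives
\begin{equation}\label{close}
\|\cG_{A'-z_0}(u)-\cG_{A_z}(u)\|_2^2=o(n)\qquad\text{uniformly in }u\ge c_0 .
\end{equation}
So the normalized traces of $G$, $G^2$, $G\tG$ and $KG$ for $A'-z_0$ and for $A_z$ differ by $o(1)$. For $u\ge c_0$ these traces are also Lipschitz in $u$ and in the shift $z$.

Condition (C2) implies $\rho\ge c_*$ and $u_*^2\ge c_*$, because $\av{G\tG}\le u_*^{-2}$. Since $\frac d{ds}\av{G(s)}^{-1}\ge1$, we get $\av{G_{A_z}(c_0^2)}^{-1}\le1-c_*/2$. Therefore, on an $\mathcal F$-measurable event of overwhelming probability, Lemma \ref{l:loc} applies conditionally on $\mathcal F$ to $A=A'-z$ for all $|z-z_0|\le c_1$. Here $c_1$ depends only on $c_*$.

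\smallskip
\emph{Proof of (i).} Since $\|\cG_A(w)\|\le1/c_0$, the lemma shows that the entries are $\prec1$ for $\eta\ge n^{-1+4\delta}$. Now use (\ref{mono}) and the fact that $\delta$ can be taken arbitrarily small.

\smallskip
\emph{Proof of (ii).} Take $\hat H=H'$ and $\delta=1/100$, and let $w=w(z,\eta)$ solve (\ref{w}) for $A=A'-z$. Put
\begin{align*}
g&=\eta\av{G_{H'-z}(\eta^2)},&\kappa&=\av{K_{H'-z}(\eta^2)},\\
g^0&=w\av{G_{A'-z}(w^2)}=(w-\eta)/\sigma^2,&\kappa^0&=\av{K_{A'-z}(w^2)}.
\end{align*}
By (\ref{Phi'}) and the implicit function theorem, $w$, $g^0$ and $\kappa^0$ have bounded first and second derivatives for $|z-z_0|\le c_1$, $0\le\eta\le1$.

Restrict $\eta$ to $[c_0t/8,8t]$. By (\ref{cG}), the first and second derivatives of $g$ and $\kappa$ are $O(t^{-3})$ there. Lemma \ref{l:loc} and a net argument show that, with overwhelming probability, $|g-g^0|+|\kappa-\kappa^0|\le t^5$ for all such $(z,\eta)$. In particular $c_0/4\le g\le5$, so the equation $tg(z_0,\eta)=\eta$ has a solution $\eta_*\in[c_0t/4,5t]$. This means that $\eta_*/\sqrt t$ solves (\ref{u}) for $t^{-1/2}(H'-z_0)$. Difference quotients with step $t^4$ show that the first derivatives of $g-g^0$ and $\kappa-\kappa^0$ at $(z_0,\eta_*)$ are $O(t)$.

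For the matrices (\ref{GK}) of $H'-z_0$ at $s=\eta_*^2$ we thus obtain, using (\ref{der}),
\begin{gather*}
\eta_*^2\av{G\tG}=-\bar\partial\kappa=-\bar\partial\kappa^0(z_0,0)+O(t),\\
\av{KG}=-\frac{\partial_\eta\kappa}{2\eta_*}=O(t^{-1}),\qquad\av{G^2}=\frac{g-\eta_*\partial_\eta g}{2\eta_*^3}\ge ct^{-3}.
\end{gather*}
By scaling, $\cN'=n\eta_*^4\av{G\tG}$ and $\rho'/t=\eta_*^2\av{G\tG}+|\av{KG}|^2/\av{G^2}$. The last fraction is $O(t)$. So it suffices to check that $-\bar\partial\kappa^0(z_0,0)=\rho+o(1)$.

Now take the matrices (\ref{GK}) of $A'-z_0$ at $s=w(z_0,0)^2$. Differentiating (\ref{w}) at $\eta=0$, we find $\bar\partial (w^2)=\overline{\av{KG}}/\av{G^2}$. Hence
\begin{equation}\label{dk}
-\bar\partial\kappa^0(z_0,0)=w^2\av{G\tG}+|\av{KG}|^2/\av{G^2}.
\end{equation}
By (\ref{close}) and (\ref{Phi'}), $w(z_0,0)=u_*+o(1)$, and the right side of (\ref{dk}) is $\rho+o(1)$.

\smallskip
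\emph{Proof of (iii).} Take the matrices (\ref{GK}) of $\hat H-z$ at $s=\eta_0^2$. Then $\cT=\sum_j\cT_j$ with $\cT_j=\eta_0^2\tG_{jj}\le1$, and $\cT_j\prec n^{-1}$ by (i). It is therefore enough to prove that
\begin{equation}\label{Tj}
\Prob(\cT_j>n^{-1-\vartheta})\le Cn^{-\vartheta/2}.
\end{equation}
Let $h$ be the $j$th column of $\hat H-z$, let $N$ be the matrix of the other columns, and put $G^{(j)}=(NN^*+\eta_0^2)^{-1}$. Choose a unit vector $u$ with $N^*u=0$, depending on $N$ only. Then $uu^*\le\eta_0^2G^{(j)}$, and the rank one perturbation formula gives
\[
\cT_j=1-h^*Gh=(1+h^*G^{(j)}h)^{-1},\qquad G^{(j)}_{ii}=G_{ii}+|K_{ji}|^2/\cT_j .
\]
On the event in (\ref{Tj}) the first identity yields $|u^*h|^2\le\eta_0^2/\cT_j\le n^{-1-\vartheta}$. The second one and (i) yield $|u_i|^2\prec n^{-1+\vartheta}$. So, up to a negligible event, $\max_i|u_i|\le\ell$ and $|\sqrt n\,u^*h|\le\ell$, where $\ell=n^{-\vartheta/2}$.

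Let $\mathcal Q(Y,l)=\sup_a\Prob(a\le Y\le a+l)$. The Kolmogorov--Rogozin inequality \cite[Chapter III]{Pe} states that for independent real $Y_i$ and $0<l_i\le l$
\[
\mathcal Q\Big(\sum_iY_i,\,l\Big)\le Cl\Big(\sum_il_i^2\big(1-\mathcal Q(Y_i,l_i)\big)\Big)^{-1/2}.
\]
By (C1) the support of $\mu$ contains three non-collinear points. Hence $\mathcal Q(\Re(e^{i\theta}\xi),c)\le1-c$ for all real $\theta$ and a small $c>0$. The same holds for $\xi'$, since $\mu_t\ge\mu/2$, and therefore for $\tilde\xi$. Condition on $N$ and take $Y_i=\Re(\bar u_ix_{ij})$, $l_i=c|u_i|$, $l=2\ell$, omitting the indices with $u_i=0$. This proves (\ref{Tj}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:loc}]
We use a recursive moment estimate in the spirit of \cite{HKR}. Write $\cG=\cG_{A+X}(\eta)$ and $W=\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$. Define $g>0$ by $ig=(2n)^{-1}\Tr\cG$; each diagonal block of $\cG$ has trace $ing$. For a deterministic $u\in[c_0/2,3]$ put $v=\cG_A(u)^*x$, so that $\|v\|\le2/c_0$. By the resolvent identity
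\begin{equation}\label{Theta}
\Theta:=v^*(W+i\sigma^2g)\cG y=\cG_A(u)_{xy}-\cG_{xy}+i(\eta+\sigma^2g-u)\,\cG_{vy}.
\end{equation}
Set $\Lambda=n^{\delta/72}$.

\smallskip
\emph{Step 1.} Let $\eta\in[n^{-1+4\delta},1]$, and suppose that $\cG_{x'y'}\prec\Lambda$ uniformly in deterministic unit $x',y'$. We claim that $\Theta\prec n^{-\delta/8}$.

Below $(a,b)$ runs over the pairs of indices lying in different halves of $\{1,\dots,2n\}$. Let $\partial_{ab}=\partial/\partial W_{ab}$, so that $\partial_{ab}\cG=-\cG e_ae_b^*\cG$, and let $\nabla$ denote either of $\partial_{ab},\partial_{ba}$. Fix $p\ge2$ and put $P=\Theta^{p-1}\bar\Theta^p$. Then
\[
\E|\Theta|^{2p}=\sum_{a,b}\bar v_a\,\E W_{ab}\cG_{by}P+i\sigma^2\,\E g\,\cG_{vy}P .
\]
Taylor's formula for $f=\cG_{by}P$ gives
\[
\E W_{ab}f=\E|W_{ab}|^2\,\E\partial_{ba}f+\E W_{ab}^2\,\E\partial_{ab}f+O\big(n^{\delta-3/2}\,\E\sup|\nabla^2f|\big),
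\]
where the supremum is over the values $|W_{ab}|\le2n^{\delta-1/2}$. The second expression in (\ref{Theta}) shows that $\nabla^j\Theta\prec\Lambda^{2+j}$ for $j\le2$. All these quantities are deterministically bounded by powers of $n$, so the bounds $\prec$ may be used under the expectation. There are three kinds of terms.

(a) The terms with $\partial_{ba}\cG_{by}=-\cG_{bb}\cG_{ay}$, together with $i\sigma^2g\,\cG_{vy}P$, add up to
\[
-n^{-1}\sum_b\cG_{bb}\,\cG_{v^by}\,P,\qquad v^b_a=(n\E|W_{ab}|^2-\sigma^2)v_a,
\]
where $v^b_a=0$ for $a$ in the same half as $b$. The variance condition gives $n^{-1}\sum_b\|v^b\|^2\le Cn^{-\delta}$. So this sum is $\prec\Lambda^2n^{-\delta/2}|\Theta|^{2p-1}$.

(b) Every other first order term contains the factor $\cG_{by}$, and the index $a$ occurs in exactly one resolvent entry, once. The coefficients $\bar v_a\E|W_{ab}|^2$ and $\bar v_a\E W_{ab}^2$ form deterministic vectors in $a$ of norm $O(1/n)$. We sum over $a$ first, using the hypothesis for these vectors, and then apply the Ward identity. The total is
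\[
\prec\Lambda^3n^{-1}\sum_b|\cG_{by}|\,\big(|\Theta|^{2p-1}+|\Theta|^{2p-2}\big)\prec\Lambda^{6}(n\eta)^{-1/2}|\Theta|^{2p-2}.
\]

(c) By the resolvent identity, changing $W_{ab}$ within the allowed range preserves the bounds $\prec\Lambda$ for the entries. With overwhelming probability it changes $\Theta$ by at most $n^{-1/4}$ and increases $|\cG_{ay}|+|\cG_{by}|$ by at most a factor $2$. Each term of $\nabla^2f$ contains $\cG_{ay}$ or $\cG_{by}$. Hence
\[
\sup|\nabla^2f|\prec\Lambda^8\big(|\cG_{ay}|+|\cG_{by}|\big)\big(|\Theta|+n^{-1/4}\big)^{2p-3}.
\]
Moreover, $n^{\delta-3/2}\sum_{a,b}|v_a|(|\cG_{ay}|+|\cG_{by}|)\le Cn^{\delta-1/2}\|\cG y\|\prec\Lambda n^\delta(n\eta)^{-1/2}$.

Since $(n\eta)^{-1/2}\le n^{-2\delta}$, the three estimates give, for every $a>0$ and large $n$,
\[
\E|\Theta|^{2p}\le n^a\Lambda^9n^{-\delta/2}\,\E\big(|\Theta|+n^{-1/4}\big)^{2p-3}.
\]
Here $\Lambda^9n^{-\delta/2}=n^{-3\delta/8}$, and the claim follows from the inequalities of H\"older and Markov.

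\smallskip
\emph{Step 2.} Suppose that $\cG_{xy}(\eta)\prec1$ uniformly in unit $x,y$ and $\eta\in[\eta_1,1]$. This is true for $\eta_1=1$. By (\ref{mono}), the hypothesis of Step 1 holds on $[\eta_2,1]$, where $\eta_2=\max\{\eta_1/\Lambda,n^{-1+4\delta}\}$. The function $\Theta$ is Lipschitz in $(\eta,u)$ with a constant $n^C$. So the bound $\Theta\prec n^{-\delta/8}$ holds simultaneously for all $\eta\in[\eta_2,1]$ and $u\in[c_0/2,3]$, both for the given pair $(x,y)$ and for all pairs $(e_a,e_a)$.

Put $\hat w(\eta)=\eta+\sigma^2g$. As long as $\hat w\in[c_0/2,3]$, we may take $u=\hat w$ in (\ref{Theta}) and get
\[
\cG_{xy}-\cG_A(\hat w)_{xy}\prec n^{-\delta/8}.
\]
Averaging over $x=y=e_a$ gives $\Phi(\hat w)-1\prec n^{-\delta/8}$. By (\ref{Phi'}), $(1/\Phi)'\ge c$, and therefore $\hat w-w\prec n^{-\delta/8}$. Since $\hat w(1)\in[1,3]$ and $w\in[c_0,2]$, continuity in $\eta$ shows that $\hat w$ stays in $[c_0/2,3]$ on all of $[\eta_2,1]$. This proves the lemma on $[\eta_2,1]$, and in particular $\cG_{xy}\prec1$ there. After at most $72/\delta$ such steps we reach $\eta=n^{-1+4\delta}$.
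\end{proof}

\section{Proof of the main results}\label{s:5}

\subsection{Proof of Theorem \ref{t:2}}
We have $\sqrt n(H-z_0)=B+\Gamma$. So the first term in (\ref{t2}) equals $\rho^{-k}$ times (\ref{repr}) at $z_j=r\zeta_j$. We may assume that the $\zeta_j$ are distinct, since otherwise both sides vanish.

Replace $F(B_k)$ by (\ref{asF}) and integrate over $v_k,v_{k-1},\dots,v_1$ in turn. By (\ref{asI}), (\ref{ash}) and H\"older's inequality,
\begin{multline*}
\int e^{\sum_{l\le j}h_{B_j}(z_l)}\,e^{-|(B_{j-1}-z_j)v_j|^2}\omega(dv_j)\\
=(2\pi\gamma)^{-1/2}(\gamma\rho)^je^{-|\zeta_j|^2}\,e^{\sum_{l<j}h_{B_{j-1}}(z_l)}(1+O(\epsilon)),
\end{multline*}
uniformly in $v_1,\dots,v_{j-1}$. All integrands are positive, so the relative errors add up to $O(\epsilon)$. Since $|V(z)|^2=\rho^{-k(k-1)/2}|V(\zeta)|^2$, the powers of $2\pi$, $\gamma$ and $\rho$ cancel. What remains is
\[
\pi^{-k}e^{-\sum_j|\zeta_j|^2}\det\{e^{\zeta_i\bar\zeta_j}\}(1+O(\epsilon))=p_k^{\rm Gin}(\zeta)(1+O(\cN^{-1/2})).\qquad\square
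\]

\subsection{Proof of Theorem \ref{t:1}}
Let $f$ be a real smooth function supported in the disc $\mathbb D_R=\{|\zeta|<R\}$, and let $m_p$ be the $p$th moment of the linear statistic of $f$ for the Ginibre process. Since $p_k^{\rm Gin}\le\pi^{-k}$, this statistic has exponential moments, and its law is determined by the $m_p$.

For a hybrid $\hat H$ write $z=z_0+\zeta/\sqrt{\rho n}$ and $U_\eta(\zeta)=\log\det((\hat H-z)(\hat H-z)^*+\eta^2)$. Girko's formula and its regularization read
\[
N_f(\hat H):=\sum_jf(\zeta_j)=\frac1{4\pi}\int\Delta f\,U_0\,d^2\zeta,\qquad L_f(\hat H):=\frac1{4\pi}\int\Delta f\,U_{\eta_0}\,d^2\zeta .
\]
By (\ref{der}), $0\le\Delta U_{\eta_0}\le C\eta_0^{-2}$, so that $|L_f|\le Cn^3$.

Let $s_1\le\dots\le s_n$ be the singular values of $\hat H-z$. Then
\[
\cR:=U_{\eta_0}-U_0=\sum_i\log(1+\eta_0^2/s_i^2)\ge0,\qquad\cT=\sum_i\frac{\eta_0^2}{s_i^2+\eta_0^2}.
\]
We use $\log(1+x)\le\frac x{1+x}(1+\log(1+x))$ for $x\ge0$, and $-\log(1-x)\le2x$ for $0\le x\le1/2$. This gives
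\begin{equation}\label{R}
|L_f-N_f|\le C\int_{\mathbb D_R}\cR,\qquad\cR\le\cT\,\big(1+\log(1+s_1^{-2})\big),\qquad\min\{\cR,1\}\le2\cT .
\end{equation}

\emph{Step 1: the Gaussian divisible matrix.} Given $H'$, the matrix $t^{-1/2}(\tilde H-z_0)$ is a deformed Ginibre matrix with deformation $t^{-1/2}(H'-z_0)$. Proposition \ref{p:res}(ii) and Theorem \ref{t:2} show that the correlation functions of its points $\zeta_j$ converge weakly to (\ref{Gin}). The exceptional event is negligible, because there are only $n$ eigenvalues. Hence $\E N_f(\tilde H)^p\to m_p$.

If $s_1\le x$, then some column of $\tilde H-z$ lies within $\sqrt n\,x$ of the span of the others. The Gaussian component thus gives $\Prob(s_1\le x)\le n^3x^2/t$. So every $L^p$ norm of $\log(1+s_1^{-2})$ is $O(\log n)$. By (\ref{R}) and Proposition \ref{p:res}(iii), $L_f(\tilde H)-N_f(\tilde H)\to0$ in every $L^p$. Therefore
\begin{equation}\label{Ltilde}
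\E L_f(\tilde H)^p\to m_p .
\end{equation}

\emph{Step 2: comparison.} Pass from $H^{[0]}=H$ to $H^{[n^2]}=\tilde H$ by replacing the entries one at a time. Fix $p$, and put $\psi(y)=1+y^{2p}$ and $a_m=\E\psi(L_f(H^{[m]}))$. Let $\phi(y)$ be either $y^p$ or $\psi(y)$. For a given $m$ let $H_x$ be the hybrid obtained from $H^{[m-1]}$ by setting the $m$th variable equal to $x\in\C$. Put $\varphi(x)=\E\phi(L_f(H_x))$.

A $j$th derivative of $U_{\eta_0}$ in $x$ is $n^{-j/2}$ times a sum of products of $j$ entries of $\cG_{H_x-z}(\eta_0)$. By Proposition \ref{p:res}(i), $\nabla^jL_f(H_x)\prec n^{j\vartheta-j/2}$ for $1\le j\le4$, \emph{uniformly in} $x\in\C$. The derivatives of $\phi$ are bounded by $C\psi$, and $\psi\ge1$. Hence for large $n$
\[
|\nabla^j\varphi(x)|\le n^{5\vartheta-j/2}\,\E\psi(L_f(H_x)),\qquad0\le j\le4 .
\]
Changing $x$ to $x'$ is a rank two perturbation of the matrix inverted in (\ref{cG}). It changes $U_{\eta_0}$ by at most $2\log(1+|x-x'|/\eta_0)$. Averaging over $|x'|\le2$, a set of $\mu$-measure at least $3/4$, we obtain
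\[
\E\psi(L_f(H_x))\le C\log^{2p}(n+|x|)\,a_{m-1}\le C(\log n)^{2p}(1+|x|/n)\,a_{m-1}.
\]
Lemma \ref{l:match} now gives
\[
\big|\E\phi(L_f(H^{[m]}))-\E\phi(L_f(H^{[m-1]}))\big|\le t\,n^{6\vartheta-2}a_{m-1}=n^{-2-4\vartheta}a_{m-1}.
\]
For $\phi=\psi$ this shows that all $a_m$ are at most $2a_{n^2}$, which is bounded by (\ref{Ltilde}). For $\phi=y^p$ it then yields $\E L_f(H)^p\to m_p$. In particular, $L_f(H)$ converges in distribution to the Ginibre linear statistic.

\smallskip
\emph{Step 3: convergence in distribution.} From here on $\hat H=H$. We show that $\int_{\mathbb D_R}\cR\to0$ in probability. By (\ref{R}) and Step 2 this gives the convergence of $N_f(H)$ for every $f$, which is the first assertion of the theorem.

By (\ref{R}) and Proposition \ref{p:res}(iii),
\begin{equation}\label{meas}
\E\int_{\mathbb D_R}\min\{\cR,1\}\to0 .
\end{equation}
Step 2, applied to a nonnegative test function equal to $1$ on $\mathbb D_{2R}$, shows that the random variables $\int_{\mathbb D_{2R}}\Delta U_{\eta_0}$ are tight. Hence so are the $L^1(\mathbb D_R)$ norms of the potentials
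\[
\mathcal P(\zeta)=\frac1{2\pi}\int_{\mathbb D_{2R}}\log\frac{4R}{|\zeta-\zeta'|}\,\Delta U_{\eta_0}(\zeta')\,d^2\zeta' .
\]
In $\mathbb D_{2R}$ the function $U_{\eta_0}+\mathcal P$ is harmonic and $U_0$ is subharmonic. So $\cR+\mathcal P$ is superharmonic there, and it is nonnegative. The weak Harnack inequality gives
\[
\|\cR\|_{L^2(\mathbb D_R)}\le\|\cR+\mathcal P\|_{L^2(\mathbb D_R)}\le C\inf_{\mathbb D_R}(\cR+\mathcal P).
\]
(It holds for positive harmonic functions and, uniformly in the pole, for the Green function of $\mathbb D_{2R}$. The Riesz decomposition extends it to all nonnegative superharmonic functions.)

By (\ref{meas}), with probability tending to one, $\cR\le1$ on at least half of $\mathbb D_R$. At some point of this set $\mathcal P\le C\|\mathcal P\|_{L^1(\mathbb D_R)}$. Thus the norms $\|\cR\|_{L^2(\mathbb D_R)}$ are tight. Finally,
\[
\int_{\mathbb D_R}\cR\le\int_{\mathbb D_R}\min\{\cR,1\}+\|\cR\|_{L^2(\mathbb D_R)}\Big(\int_{\mathbb D_R}\min\{\cR,1\}\Big)^{1/2}\to0
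\]
in probability.

\smallskip
\emph{Step 4: correlation functions.} Let $\|A_z\|\le n^C$. We use \cite[Theorem 2.1]{TV08}: if $\xi$ has a finite nonzero variance, then for all $C',D$ there is $D'$ such that for every deterministic $M$ with $\|M\|\le n^{C'}$ the least singular value of $M+\{\xi_{ij}\}$ is below $n^{-D'}$ with probability $O(n^{-D})$.

Outside this event, $\cR\le C\cT\log n$ by (\ref{R}). We also have the crude bound
\[
\cR\le n\log(1+\|H-z\|^2)+2\sum_j\log_+|\lambda_j-z|^{-1},
\]
which gives $\E\int_{\mathbb D_R}\cR^{2p}=O(n^{3p})$. Take $D>3p$. Proposition \ref{p:res}(iii) and the Cauchy--Schwarz inequality then yield $\E\int_{\mathbb D_R}\cR^p\to0$. Consequently $\E N_f(H)^p\to m_p$ for all $p$ and $f$. So the number of points $\zeta_j$ in any disc has bounded moments of all orders. The sums in (\ref{t1}) converge in distribution by Step 3 and are uniformly integrable, and (\ref{t1}) follows. $\square$

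\section{Appendix}

\begin{proof}[Proof of Lemma \ref{l:match}]
By (C1), $\mu$ is not supported on a line. The same is true for its restriction $\mu_1$ to a sufficiently large disc. Hence for a small $c>0$ the functional
\[
\ell(P)=\int P\,d\mu_1-c\,\partial\bar\partial P(0),
\]
defined on real polynomials of degree at most $3$ on $\mathbb R^2$, is strictly positive on the squares of nonzero affine functions. A nonnegative polynomial of degree at most $3$ has degree at most $2$ and is a sum of such squares. So $\ell(P)>0$ for every nonzero $P\ge0$.

By the separation theorem, $\ell$ lies in the convex cone generated by the point evaluations. That is, $\ell(P)=\int P\,d\mu_2$ for a finitely supported positive measure $\mu_2$. Put $\nu=(\mu_1-\mu_2)/c$. Then
\begin{equation}\label{nu}
\int P\,d\nu=\partial\bar\partial P(0)\qquad\text{if }\deg P\le3,
\end{equation}
and the assertions on $\mu_t$ hold for $t\le c/2$.

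Let $\varphi_1=\partial\bar\partial\varphi$. Taylor's formula in $\sqrt t\chi$ gives
\[
\E\varphi(\tilde\xi)=\E\varphi(\xi')+t\,\E\varphi_1(\xi')+O(t^2n^{-2}).
\]
We have $|\varphi_1(x)-\varphi_1(0)-\nabla\varphi_1(0)\cdot x|\le Cn^{-2}|x|^2$ for all $x$. For $|x|\le n$ this is Taylor's formula, and for $|x|>n$ each of the three terms obeys the bound. Hence $\E\varphi_1(\xi')=\varphi_1(0)+O(n^{-2})$. On the other hand, by (\ref{nu}) and the compactness of the support of $\nu$,
\[
\E\varphi(\xi')=\E\varphi(\xi)-t\int\varphi\,d\nu=\E\varphi(\xi)-t\varphi_1(0)+O(tn^{-2}).
\]
Combining these relations we obtain the lemma.
\end{proof}

\textit{Two examples.} Let $\xi$ be a standard complex Gaussian, let $n$ be even, and take $A_0=\left(\begin{smallmatrix}0&aI\\0&0\end{smallmatrix}\right)$ with blocks of size $n/2$.

\smallskip
(a) \emph{The order of the error in (\ref{t2}) is optimal.} Take $a=1$, and put $x=|z_0|^2$, $m=s+x$. Then $\av{\log(A_zA_z^*+s)}=\frac12\log(m^2+s)$. Equation (\ref{u}) becomes $m^2+s=m+\frac12$, that is, $m=(x+\frac12)^{1/2}$. The computation leading to (\ref{dk}) gives
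\[
\rho(z_0)=\frac{d}{dx}\,\frac{xm}{m+1/2}.
\]
For small $z_0>0$ the derivative of $\rho$ is nonzero, and $\cN$ is of order $n$. Suppose that (\ref{t2}) held for $k=1$ with an error $o(\cN^{-1/2})$. Computing $p_1(z_0+n^{-1/2})$ from the two centers $z_0$ and $z_0+n^{-1/2}$, we would get $\rho(z_0+n^{-1/2})-\rho(z_0)=o(n^{-1/2})$, a contradiction.

\smallskip
(b) \emph{A lower bound on $u_*$ is not sufficient.} Take $z_0=0$. Then $u_*^2\ge1/2$ for every $a$. Let $H_{21}$ be the lower left block of $H_0$. Conjugation by $\diag\{I,\sqrt aI\}$ shows that, for fixed $n$ and $a\to\infty$, the spectrum of $a^{-1/2}H$ tends to that of $\left(\begin{smallmatrix}0&I\\H_{21}&0\end{smallmatrix}\right)$. The latter consists of both square roots of the eigenvalues of $H_{21}$. So if $a=a_n$ grows fast enough, the ratio of the two eigenvalues of $H$ nearest to the origin tends to $-1$ in probability. No dilation of the spectrum can then converge to the Ginibre process.

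\end{document}
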